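\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cov}{cov}

\begin{document}

\title{A square root law for triangulations and covers of simplotopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $d$-dimensional product of simplices, or \emph{simplotope}, has a standard triangulation whose size $S$ is a multinomial coefficient. We prove that its minimal triangulation has size between $\sqrt S$ and $\pi^d\sqrt S$, whether or not extra vertices are allowed. In particular the $d$-cube can be triangulated with fewer than $\pi^d\sqrt{d!}$ simplices, where the best earlier bound was $O(0.816^d\,d!)$. When the factors have bounded dimension, we determine the size of a minimal simplicial cover up to a subexponential factor. For the product of $s$ segments and $t$ triangles it is $e^{o(d)}(2/\pi)^t(\pi\sqrt d/e)^d$, where $d=s+2t$. This gives new lower bounds for triangulations, already for cubes, and no argument through covers can improve their exponential rate.
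\end{abstract}

\maketitle

\section{Introduction}

How few simplices are needed to triangulate a polytope? The question has been studied most for the $d$-cube, in part because small triangulations speed up simplicial fixed point algorithms. Those algorithms also run on \emph{simplotopes}, the products of simplices, which are the spaces of mixed strategies of finite games. Here a \emph{triangulation} is a face-to-face decomposition into simplices, possibly with new vertices. A \emph{vertex simplex} of a polytope $P$ is a full-dimensional simplex spanned by vertices of $P$. A \emph{vertex triangulation} uses only such simplices, and a \emph{cover} is any family of vertex simplices whose union is $P$.

Bliss and Su \cite{BS} proved that no triangulation is smaller than a minimal cover. Seacrest and Su \cite{SS} used this to show that the standard triangulation of a product of two simplices is minimal. They also developed a linear program that bounds from below the size of a cover of $\Pi(s,t)$, the product of $s$ segments and $t$ triangles, and solved it up to dimension $15$. They asked for better bounds, and for extensions to other factors.

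In high dimensions, the known bounds are far apart even for cubes. Using hyperbolic volume, Smith \cite{Sm} obtained the lower bound $\frac12 6^{d/2}(d+1)^{-(d+1)/2}d!$; see also Marshall \cite{Ma}. Glazyrin \cite{Gl} improved this to $(d+1)^{(d-1)/2}$ for dissections into vertex simplices. Both bounds are $\sqrt{d!}$ up to exponential factors. On the other side, Orden and Santos \cite{OS}, building on Haiman \cite{Ha}, found vertex triangulations of size $O(0.816^d\,d!)$. They asked whether the \emph{efficiency} $(\text{size}/d!)^{1/d}$ of a minimal one tends to zero.

In this paper we close this gap up to an exponential factor, for all simplotopes at once. For covers we go further and find the exponential factor as well.

\section{Summary of Results}

Throughout,
$$P=\Delta^{c_1}\times\cdots\times\Delta^{c_n},\qquad c_i\ge1,\qquad d=c_1+\cdots+c_n .$$
The standard (staircase) triangulation of $P$ has $S(P)=d!/(c_1!\cdots c_n!)$ simplices. Let $T(P)$, $T^v(P)$ and $C(P)$ be the minimal sizes of a triangulation, a vertex triangulation and a cover. Let $C^*(P)$ be the least number of arbitrary simplices whose union is $P$. Then
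$$C^*(P)\le C(P)\le T(P)\le T^v(P),$$
where the middle inequality is \cite[Theorem 1]{BS} and the others are immediate. A lower bound for $C^*$ also applies to all dissections. We put
$$\omega_a=\frac{\pi^{(a+1)/2}}{\Gamma(\frac{a+1}2)},\qquad \Omega(P)=\omega_{c_1}\cdots\omega_{c_n},\qquad L(P)=\Omega(P)\Bigl(\frac{\sqrt d}{e}\Bigr)^d .$$

\begin{theorem}\label{thm:all}
For every simplotope $P$,
$$\sqrt{S(P)}\le\frac{\Omega(P)}{\omega_d}\le C^*(P)\le T^v(P)\le\sqrt{\frac{d!}{d+1}}\;\Omega(P)\le\pi^d\sqrt{\frac{S(P)}{d+1}} .$$
\end{theorem}

\begin{theorem}\label{thm:cover}
Fix $c$. Uniformly over simplotopes whose factors have dimension at most $c$, as $d\to\infty$,
$$C^*(P)=e^{o(d)}L(P)\qquad\text{and}\qquad C(P)=e^{o(d)}L(P).$$
\end{theorem}

Since $\omega_1=\pi$ and $\omega_2=2\pi$, Stirling's formula gives the following for the family studied in \cite{SS}.

\begin{corollary}\label{cor:st}
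As $d=s+2t\to\infty$,
$$C(\Pi(s,t))=e^{o(d)}\Bigl(\frac2\pi\Bigr)^t\Bigl(\frac\pi e\Bigr)^d d^{d/2},$$
and
$$C(\Pi(s,t))\le T(\Pi(s,t))\le T^v(\Pi(s,t))\le e^{o(d)}\Bigl(\frac2\pi\Bigr)^t\Bigl(\frac\pi{\sqrt e}\Bigr)^d d^{d/2}.$$
\end{corollary}

Table \ref{table} compares the case $t=0$ with earlier work. The efficiency of a minimal triangulation of the cube lies between $(1-o(1))\pi/\sqrt d$ and $(1+o(1))\pi\sqrt{e/d}$, which answers the question of Orden and Santos. We do not determine the exact exponential factor for triangulations; see Section \ref{sec:discussion}.

\begin{table}[h]
\begin{center}
\begin{tabular}{|l|l|l|}\hline
Source & Applies to & $\gamma$\\ \hline
Hadamard's inequality & $C^*$ & $\ge 2/e\approx0.736$\\
Smith \cite{Sm} & $C^*$ & $\ge\sqrt6/e\approx0.901$\\
Glazyrin \cite{Gl} & vertex dissections & $\ge1$\\
Orden--Santos \cite{OS} & $T^v$ & $\le(0.301+o(1))\sqrt d$\\ \hline
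Theorem \ref{thm:cover} & $C^*$, $C$ & $=\pi/e\approx1.156$\\
Theorem \ref{thm:all} & $T$, $T^v$ & $\le\pi/\sqrt e\approx1.905$\\ \hline
\end{tabular}
\end{center}
\bigskip
\caption{\label{table}Asymptotic bounds for the $d$-cube, with sizes written as $(\gamma+o(1))^d d^{d/2}$.}
\end{table}

Section \ref{sec:background} introduces a weighted volume for which $P$ has volume $\Omega(P)$. In Section \ref{sec:triangulations} we prove Theorem \ref{thm:all}, using random heights to produce the triangulation. Section \ref{sec:lower} proves the lower bound in Theorem \ref{thm:cover}. For the matching upper bound, we construct in Section \ref{sec:large} simplices of nearly maximal volume with a prescribed centroid, and we assemble them into a cover in Section \ref{sec:cover}.

\section{Background}\label{sec:background}

\subsection*{Coordinates and Class}
A point $x\in P$ has \emph{standard coordinates} $x^i_j\ge0$, where $1\le i\le n$, $0\le j\le c_i$ and $\sum_jx^i_j=1$. There are $d+n\le2d$ of them, and the norms $\|\cdot\|_p$ refer to them. Dropping each $x^i_0$ gives the \emph{reduced coordinates}, which place $P$ in $\R^d$. Volumes and covariance matrices refer to these.

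The \emph{class} $\cl(\sigma)$ of a list $\sigma$ of points $v_0,\dots,v_d\in\R^d$ is the absolute value of the determinant with rows $(1,v_k)$. We identify $\sigma$ with its convex hull, so that $\cl(\sigma)=d!\vol(\sigma)$.

\subsection*{A Weighted Volume}
On the interior of $P$, define
$$w(x)=\prod_{i,j}(x^i_j)^{-1/2}.$$
Dirichlet's integral gives $\int_Pw=\Omega(P)$. Statisticians know $w$ as the Jeffreys density, the volume form of the Fisher metric. It will play the role that hyperbolic volume plays in \cite{Ma,Sm}.

Let $\mu_x$ be the distribution on the vertices of $P$ under which the factors are independent and the mean is $x$. Its covariance matrix $\Sigma_x$ is block diagonal. The block of a factor with coordinates $x_0,\dots,x_a$ has entries $x_j\delta_{jk}-x_jx_k$ for $1\le j,k\le a$, and its determinant is $x_0x_1\cdots x_a$. Hence
\begin{equation}\label{eq:det}
\det\Sigma_x=\prod_{i,j}x^i_j=w(x)^{-2}.
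\end{equation}

\subsection*{Two Facts about Determinants}

\begin{lemma}\label{lem:CB}
Give the points $v_1,\dots,v_N\in\R^d$ probabilities $\lambda_1,\dots,\lambda_N$, and let $\Sigma$ be the covariance matrix. Then
$$\det\Sigma=\sum_{|I|=d+1}\cl\bigl((v_k)_{k\in I}\bigr)^2\prod_{k\in I}\lambda_k .$$
\end{lemma}

\begin{proof}
The Schur complement of the top left entry of $\sum_k\lambda_k(1,v_k)^\top(1,v_k)$ is $\Sigma$. Expand the determinant of this matrix by the Cauchy--Binet formula.
\end{proof}

We will use \emph{Fischer's inequality}: the determinant of a positive semidefinite matrix is at most the product of the determinants of its diagonal blocks. The next lemma extends Glazyrin's form of Hadamard's inequality \cite{Gl}, which is the case of equal weights on vertices of a cube.

\begin{lemma}\label{lem:had}
Let $\sigma$ be a list of points $v_0,\dots,v_d\in P$, and let $y=\sum\lambda_kv_k$ be a convex combination of them. Then
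$$\cl(\sigma)^2\,\lambda_0\cdots\lambda_d\le\prod_{i,j}y^i_j .$$
\end{lemma}

\begin{proof}
By Lemma \ref{lem:CB}, the left side is the determinant of the covariance matrix of a random point of $P$ with mean $y$. Every $z$ in a standard simplex satisfies $(\sum_j\alpha_jz_j)^2\le\sum_j\alpha_j^2z_j$ for all real $\alpha_j$. So each diagonal block of this covariance matrix is at most the corresponding block of $\Sigma_y$ in the semidefinite order. Now apply Fischer's inequality and (\ref{eq:det}).
\end{proof}

\section{Triangulations of Arbitrary Simplotopes}\label{sec:triangulations}

\subsection*{Random Heights}
Give each vertex $v$ of $P$ the height $h_v=\log E_v$, where the $E_v$ are independent exponential variables of mean $1$. Thus $h_v$ has density $\exp(h-e^h)$, and $\Pr(h_v>h)=\exp(-e^h)$. Almost surely every lower facet of the lifted polytope is a simplex. These facets then project to a regular vertex triangulation $\mathcal T$ of $P$.

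Random heights on lattice points were studied in dimension one by Baccelli and Tran \cite{BT}. A continuous relative of $\mathcal T$ is the Gaussian--Delaunay tessellation of Gusakova, Kabluchko and Th\"ale \cite{GKT}. Our choice of distribution is useful because it gives an exact formula.

\begin{proposition}\label{prop:gumbel}
For every vertex simplex $\sigma$ of $P$,
$$\Pr(\sigma\in\mathcal T)=d!\,\cl(\sigma)\int_P\Bigl(\prod_{v\text{ vertex of }\sigma}\mu_x(v)\Bigr)w(x)^2\,dx .$$
\end{proposition}

\begin{proof}
Let $v_0,\dots,v_d$ be the vertices of $\sigma$, and let $\ell(x)=t+\theta\cdot x$ be the affine function on $\R^d$ with $\ell(v_k)=h_{v_k}$. Then $\sigma\in\mathcal T$ exactly when $h_u>\ell(u)$ for all other vertices $u$ of $P$. The linear map $(t,\theta)\mapsto(\ell(v_k))_k$ has Jacobian $\cl(\sigma)$. Writing $Z(\theta)=\sum_ue^{\theta\cdot u}$, with the sum over all vertices of $P$, we get
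\begin{align*}
\Pr(\sigma\in\mathcal T)&=\cl(\sigma)\int_{\R^d}\int_\R\exp\Bigl((d+1)t+\sum_k\theta\cdot v_k-e^tZ(\theta)\Bigr)dt\,d\theta\\
&=d!\,\cl(\sigma)\int_{\R^d}\prod_{k=0}^d\frac{e^{\theta\cdot v_k}}{Z(\theta)}\,d\theta .
\end{align*}
Now $e^{\theta\cdot v}/Z(\theta)=\mu_x(v)$, where $x^i_j=e^{\theta^i_j}/(1+\sum_ke^{\theta^i_k})$ for $j\ge1$. The map $\theta\mapsto x$ is a diffeomorphism from $\R^d$ onto the interior of $P$, and its Jacobian matrix is $\Sigma_x$. By (\ref{eq:det}), $d\theta=w(x)^2dx$.
\end{proof}

For example, in the square, the triangle with vertices $(0,0)$, $(1,0)$, $(0,1)$ has probability $2\iint(1-x)(1-y)\,dx\,dy=1/2$, as symmetry requires.

\begin{proof}[Proof of Theorem \ref{thm:all}]
Fix an interior point $x$, and write $\mu_x^\sigma$ for the product in Proposition \ref{prop:gumbel}. Summing over vertex simplices, we have $\sum_\sigma\mu_x^\sigma\le1/(d+1)!$. By Lemma \ref{lem:CB} and (\ref{eq:det}), we also have $\sum_\sigma\cl(\sigma)^2\mu_x^\sigma=w(x)^{-2}$. The Cauchy--Schwarz inequality gives
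$$\sum_\sigma\cl(\sigma)\mu_x^\sigma\le\frac1{w(x)\sqrt{(d+1)!}} .$$
So the expected size of $\mathcal T$ is at most
$$\frac{d!}{\sqrt{(d+1)!}}\int_Pw=\sqrt{\frac{d!}{d+1}}\;\Omega(P),$$
and some choice of heights does at least this well.

Next let $\sigma\subset P$ be any $d$-simplex, with vertices $v_k$. By Lemma \ref{lem:had},
$$\int_\sigma w=\cl(\sigma)\int_{\Delta^d}w\Bigl(\sum_k\lambda_kv_k\Bigr)d\lambda\le\int_{\Delta^d}(\lambda_0\cdots\lambda_d)^{-1/2}d\lambda=\omega_d .$$
Hence $C^*(P)\ge\Omega(P)/\omega_d$.

It remains to compare $\Omega(P)$ with $S(P)$. The duplication formula for $\Gamma$ gives $\omega_a^2=(2\pi)^ar_a/a!$, where $1/r_a$ is the mean of $\cos^a\phi$ on $[0,\pi/2]$. Chebyshev's integral inequality gives $r_{a+b}\le r_ar_b$. Therefore
$$r_d\le r_{c_1}\cdots r_{c_n}\le r_1^d=(\pi/2)^d .$$
The left inequality says that $\Omega(P)^2/\omega_d^2\ge S(P)$, and the right one says that $d!\,\Omega(P)^2\le\pi^{2d}S(P)$.
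\end{proof}

\section{A Lower Bound for Covers}\label{sec:lower}

From now on all factors have dimension at most $c$, and implied constants may depend on $c$.

The bound $\int_\sigma w\le\omega_d$ is wasteful, because the right side of Lemma \ref{lem:had} varies much more slowly over $\sigma$ than the left side does. We improve it by cutting $\sigma$ into a few pieces on which the weight is almost constant, and applying the lemma only at their centroids.

\begin{lemma}\label{lem:piece}
Let $Q$ be a convex body with centroid $y$, contained in a $d$-simplex $\sigma\subset P$. Then $w(y)\vol(Q)\le(d+1)(e/\sqrt d)^d$.
\end{lemma}

\begin{proof}
Let $\lambda_0,\dots,\lambda_d$ be the barycentric coordinate functions of $\sigma$, and put $m_k=\lambda_k(y)>0$. We may assume that $m_0\ge1/(d+1)$. The function $f=\sum_{k\ge1}\lambda_k/m_k$ has average $d$ on $Q$. By Jensen's inequality, and then by extending the integral to all $\lambda_1,\dots,\lambda_d\ge0$,
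$$e^{-d}\vol(Q)\le\int_Qe^{-f}\le\cl(\sigma)\,m_1\cdots m_d\le(d+1)\cl(\sigma)\,m_0\cdots m_d .$$
By Lemma \ref{lem:had} and the inequality of arithmetic and geometric means,
$$w(y)\cl(\sigma)\,m_0\cdots m_d\le(m_0\cdots m_d)^{1/2}\le d^{-d/2}.\qedhere$$
\end{proof}

\begin{proposition}\label{prop:lower}
We have $C^*(P)\ge e^{-o(d)}L(P)$.
\end{proposition}

\begin{proof}
Fix $\delta>0$, and put $w_\eta(x)=\prod_{i,j}(x^i_j+\eta)^{-1/2}$. Apply monotone convergence to each of $\Delta^1,\dots,\Delta^c$. This gives an $\eta>0$, depending only on $\delta$ and $c$, such that $\int_Pw_\eta\ge e^{-\delta d}\Omega(P)$. Note that
$$|\log w_\eta(x)-\log w_\eta(y)|\le\|x-y\|_1/(2\eta).$$

Let $\sigma\subset P$ be a $d$-simplex. We cut it up by Maurey's sampling argument \cite{Pi}. Given $x\in\sigma$, draw $k=\lceil\sqrt d\,\rceil$ vertices of $\sigma$ independently, using the barycentric coordinates of $x$ as probabilities, and let $z$ be their average. Points of $P$ have squared Euclidean norm at most $d$, so $\mathbb E\|x-z\|_2^2\le d/k$. Thus some outcome satisfies $\|x-z\|_1\le\sqrt{2d}\sqrt{d/k}\le2d^{3/4}$.

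There are at most $(d+1)^k$ possible averages $z$. So $\sigma$ is a union of that many compact convex sets $Q$ of $\|\cdot\|_1$-diameter at most $4d^{3/4}$. If such a $Q$ has positive volume and centroid $y$, then $w_\eta\le e^{2d^{3/4}/\eta}w(y)$ on $Q$. Lemma \ref{lem:piece} now gives
$$\int_\sigma w_\eta\le(d+1)^{k+1}e^{2d^{3/4}/\eta}\Bigl(\frac e{\sqrt d}\Bigr)^d .$$
Hence $C^*(P)\ge e^{-2\delta d}L(P)$ for large $d$.
\end{proof}

\section{Simplices of Large Class}\label{sec:large}

By Lemma \ref{lem:had}, a simplex with centroid $p$ has class at most $(d+1)^{(d+1)/2}/w(p)$. At the center of a cube, Hadamard matrices attain this bound. We need to come close to it near every interior point of $P$. For a cube, this asks for nearly orthogonal two-valued columns with arbitrary biases.

Our plan is to expand a biased function in characters. We give each character a share of the rank proportional to its squared coefficient, and then pack the shares together by a hypergraph matching. This plan, including the use of one auxiliary factor that degenerates at each frequency, is adapted from OpenAI's construction of flat Littlewood polynomials \cite{OA1,OA2}. We carry it out for matrices over $\F$, and no result of those papers is needed.

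\subsection*{Packing Linear Images}
We use Pippenger's theorem \cite[Theorem 4.7.1]{AS} in the following form. For each $k$ and $\eps>0$ there is a $\gamma>0$ with this property: if a $k$-uniform hypergraph is regular of degree $D\ge1$, and any two vertices lie in at most $\gamma D$ common edges, then some matching covers all but an $\eps$ fraction of the vertices.

\begin{lemma}\label{lem:pack}
Let $Y_1,\dots,Y_g$ be disjoint nonempty sets of nonzero vectors in a finite vector space $W$ over $\F$. Let $s=\max|Y_j|$ and $\eps>0$. For all large $M$ there are at least $(1-\eps)2^M/s$ injective linear maps $A:W\to\F^M$ such that, for each fixed $j$, the sets $A(Y_j)$ are pairwise disjoint.
\end{lemma}

\begin{proof}
After enlarging $W$ and the sets, we may assume that $|Y_j|=s$ for all $j$. Form the hypergraph on $(\F^M\setminus\{0\})\times\{1,\dots,g\}$ whose edges are the sets $\bigcup_jA(Y_j)\times\{j\}$ with $A$ injective and linear. Since $GL_M(\F)$ acts transitively on these maps, a uniformly random $A$ gives a uniformly random edge. This edge contains any given vertex with probability $s/(2^M-1)$. Two distinct vertices of an edge come from distinct nonzero vectors of $W$, which are linearly independent. So the edge contains two given vertices with probability at most $s^2/((2^M-1)(2^M-2))$. The ratio of these probabilities tends to zero, and Pippenger's theorem applies.
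\end{proof}

\subsection*{A Nearly Orthogonal Array}
The \emph{spectrum} of a function $\psi:\F^r\to\R$ is the set of $m\in\F^r$ for which the character $z\mapsto(-1)^{m\cdot z}$ occurs in the Fourier expansion of $\psi$.

\begin{proposition}\label{prop:array}
Let $\psi_1,\dots,\psi_g:\F^r\to\R$ have mean $0$, mean square $1$ and disjoint spectra, and let $0<\eps<1/4$. For every large integer $K_0$ there are an integer $K$ with $(1-2\eps)K_0\le K\le K_0$ and an array $(Z_{ab})$ of elements of $\F^r$, with $N=gK$ rows and $K$ columns, such that:
\begin{enumerate}
\item each column takes every value in $\F^r$ equally often;
\item the $N\times N$ matrix $\Phi$ with entries $\Phi_{a,(b,j)}=\psi_j(Z_{ab})$ has at least $(1-3\eps)N$ singular values that are at least $\sqrt N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call the elements of the spectra \emph{modes}. Each mode $m$ is nonzero and belongs to just one $\psi_j$, whose index we denote by $j(m)$. Thus
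$$\psi_j(z)=\sum_{j(m)=j}a_m(-1)^{m\cdot z},\qquad\sum_{j(m)=j}a_m^2=1 .$$

\emph{Choosing the sizes.} Paley \cite{Pa} constructed a Hadamard matrix of order $q+1$ for each prime $q\equiv3\pmod4$, and the ratio of consecutive such primes tends to $1$. So there is a $\Lambda_0$ such that, for every $\Lambda\ge\Lambda_0$ and every mode $m$, some Hadamard matrix $H_m$ has order $s_m$ with
\begin{equation}\label{eq:sizes}
\Lambda\le a_m^2s_m\le(1+\eps)\Lambda .
\end{equation}
Write $gK_0=4^M\Lambda$ with $M$ an integer and $\Lambda_0\le\Lambda<4\Lambda_0$. Only finitely many tuples $(s_m)$ arise in this range of $\Lambda$. Hence $M$ is as large as we please in terms of $(s_m)$ once $K_0$ is large.

Let $\mathcal K=\prod_m\{1,\dots,s_m\}$ and $\kappa=|\mathcal K|$. For $k\in\mathcal K$, let $k_{-m}$ denote $k$ with the entry $k_m$ omitted. Put
$$W=\F^r\oplus\bigoplus_m\bigl(\F^r/\{0,m\}\bigr)^{s_m}.$$
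For $k\in\mathcal K$ define an injective linear map $B_k:\F^r\to W$ as follows. The first component of $B_kz$ is $z$. Its component in the summand of $m$ has the coset of $z$ in position $k_m$ and zeros elsewhere. The coset of a mode $m$ modulo a mode $m'$ vanishes only when $m=m'$. Consequently,
\begin{equation}\label{eq:key}
\text{the vector $B_km$ determines, and is determined by, the pair $(m,k_{-m})$.}
\end{equation}
Let $Y_j=\{B_km:k\in\mathcal K,\ j(m)=j\}$ and $Y=\bigcup_jY_j$. The sets $Y_j$ are disjoint and avoid $0$. By (\ref{eq:key}) and (\ref{eq:sizes}),
\begin{equation}\label{eq:Y}
\frac\kappa{(1+\eps)\Lambda}\le|Y_j|=\sum_{j(m)=j}\frac\kappa{s_m}\le\frac\kappa\Lambda .
\end{equation}

\emph{Defining the array.} Let $R=\lfloor(1-\eps)2^M\Lambda/(g\kappa)\rfloor$. For large $M$ we have $R\ge(1-2\eps)2^M\Lambda/(g\kappa)$. Apply Lemma \ref{lem:pack} twice, first to the single set $Y$ and then to $Y_1,\dots,Y_g$. We obtain injective linear maps
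$$A_1,\dots,A_R\quad\text{and}\quad A'_1,\dots,A'_{gR}$$
from $W$ to $\F^M$. The sets $A_l(Y)$ are disjoint, and for each $j$ the sets $A'_u(Y_j)$ are disjoint.

Index the rows of the array by triples $(u,k,x)$ and its columns by triples $(l,k',y)$, where $1\le u\le gR$, $1\le l\le R$, $k,k'\in\mathcal K$ and $x,y\in\F^M$. Then $K=R\kappa2^M$ lies in the required range, and there are $N=gK\le4^M\Lambda$ rows. Choose $t_m\in\F^r$ with $m\cdot t_m=1$, and write $H_m=(-1)^{\tau_m}$ entrywise. Define the entry in row $(u,k,x)$ and column $(l,k',y)$ to be
$$Z=(A_lB_{k'})^\top x+(A'_uB_k)^\top y+t(k,k'),\qquad t(k,k')=\sum_m\tau_m(k_m,k'_m)\,t_m .$$
The map $(A_lB_{k'})^\top$ is onto $\F^r$, so letting $x$ vary proves (1).

\emph{Finding the singular values.} We have
$$\psi_j(Z)=\sum_{j(m)=j}a_m\,(-1)^{m\cdot t(k,k')}\,(-1)^{(A_lB_{k'}m)\cdot x}\,(-1)^{(A'_uB_km)\cdot y}.$$
Apply the orthogonal Fourier transform in $x$ to the rows of $\Phi$, and in $y$ to its columns. This preserves singular values. The new matrix has rows $(u,k,\xi)$ and columns $(l,k',\zeta,j)$. Its entry is $2^Ma_m(-1)^{m\cdot t(k,k')}$ if there is a mode $m$ with
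$$\xi=A_lB_{k'}m,\qquad\zeta=A'_uB_km,\qquad j=j(m),$$
and is zero otherwise.

Label each nonzero entry by $(u,l,m,k_{-m},k'_{-m})$. The row of the entry determines its label: $\xi$ determines $l$ and $B_{k'}m$, and we apply (\ref{eq:key}). So does the column, because $(\zeta,j)$ determines $u$ and $B_km$. Thus entries with different labels lie in different rows and different columns.

By (\ref{eq:key}) again, the entries with a given label fill an $s_m\times s_m$ block, with rows indexed by $k_m$ and columns by $k'_m$. On this block, $m\cdot t(k,k')$ equals $\tau_m(k_m,k'_m)$ plus a constant. So the block is $\pm2^Ma_mH_m$, and all its singular values equal
$$2^M|a_m|\sqrt{s_m}\ge2^M\sqrt\Lambda\ge\sqrt N .$$
The number of singular values found in this way is
$$gR^2\sum_m\Bigl(\frac\kappa{s_m}\Bigr)^2s_m=gR^2\kappa|Y|=N\,\frac{R|Y|}{2^M}\ge\frac{1-2\eps}{1+\eps}\,N\ge(1-3\eps)N,$$
where we used (\ref{eq:Y}).
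\end{proof}

\subsection*{From Arrays to Simplices}
Call an interior point $f=(f_0,\dots,f_a)$ of $\Delta^a$ \emph{dyadic} if the numbers
$$q_j=\frac{f_j}{1-f_1-\cdots-f_{j-1}}\qquad(1\le j\le a)$$
are dyadic rationals. The map $f\mapsto q$ is a homeomorphism from the interior of $\Delta^a$ onto $(0,1)^a$, so dyadic points are dense.

\begin{proposition}\label{prop:large}
Let $\mathcal F$ be a finite set of dyadic points of simplices, and let $\eps>0$. If $d$ is large enough, then for every $P$ and every $p\in P$ whose $n$ components all lie in $\mathcal F$, there is a vertex simplex $\sigma$ whose centroid $o$ satisfies $\|o-p\|_\infty\le\eps$, and for which
$$\cl(\sigma)\ge e^{-\eps d}\,\frac{(d+1)^{(d+1)/2}}{w(p)} .$$
\end{proposition}

\begin{proof}
Fix $\delta>0$, small in terms of $\eps$. We first embed $P$ in a power of a bounded simplotope. Let $\gamma$ be the sum, over $f\in\mathcal F$, of the dimension of the simplex containing $f$, and let $K_1=\lceil\delta d/\gamma\rceil$. If $f$ occurs $n_f$ times in $p$, take $\lceil n_f/K_1\rceil$ copies of $f$ and of its simplex. The product of all these copies is a point $p_0$ in a simplotope $P_0$. Its dimension $g$ satisfies $g\le d/K_1+\gamma\le\gamma/\delta+\gamma$, so there are only finitely many possible pairs $(P_0,p_0)$. For large $d$ we have $gK_1\le(1+2\delta)d$. The pair $(P,p)$ is obtained from the $K_1$-th power of $(P_0,p_0)$ by deleting factors.

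Next we choose the functions. Consider a factor $\Delta^a$ of $P_0$, with its point $f$. Take separate blocks $z_1,\dots,z_a$ of binary variables, and $\{0,1\}$-valued functions $b_j(z_j)$ with means $q_j$. The formulas $x_j=b_j\prod_{i<j}(1-b_i)$, for $1\le j\le a$, define a random vertex of $\Delta^a$ with mean $f$. The functions
$$x_j-q_j(1-x_1-\cdots-x_{j-1})=(b_j-q_j)\prod_{i<j}(1-b_i)$$
have mean zero. Their spectra are disjoint, because each character in the $j$-th function involves $z_j$ and no later block. Normalize them to have mean square $1$, and use separate variables for different factors.

We now have a map from some $\F^r$ to the vertices of $P_0$ that carries the uniform distribution to $\mu_{p_0}$. We also have functions $\psi_1,\dots,\psi_g$ as in Proposition \ref{prop:array}. Those belonging to one factor are affine coordinates on that factor, and their covariance matrix under $\mu_{p_0}$ is the identity.

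Apply Proposition \ref{prop:array} with $K_0=\lceil(1+\delta)K_1\rceil$ and with a parameter $\eps_1$ that is small in terms of $\delta$ and $g$. For large $d$ we get $N\le(1+4\delta)d$. The matrix $G=\Phi^\top\Phi/N$ is positive semidefinite and has unit diagonal. At least $\rho=\lceil(1-3\eps_1)N\rceil$ of its eigenvalues are at least $1$, so its principal $\rho\times\rho$ minors sum to at least $1$. One of them is therefore at least $\binom N\rho^{-1}\ge e^{-\delta d}$. By Fischer's inequality, deleting further indices cannot decrease this minor.

At least $K-3\eps_1gK\ge K_1$ columns of the array have all $g$ of their indices in the minor. Keep $K_1$ of these columns, and delete the factors that do not belong to $P$. The rows now give a list of $N$ vertices of $P$. By (1), their mean is $p$. Their covariance matrix in the coordinates $\psi_j$ is a principal submatrix of our minor. Changing back to reduced coordinates, their covariance matrix $\Sigma$ satisfies
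$$\det\Sigma\ge e^{-\delta d}\det\Sigma_p=e^{-\delta d}w(p)^{-2}.$$
In particular $N\ge d+1$. By Lemma \ref{lem:CB}, some $d+1$ members of the list span a simplex $\sigma$ with
$$\cl(\sigma)^2\ge\binom N{d+1}^{-1}(d+1)^{d+1}e^{-\delta d}w(p)^{-2}.$$
The binomial coefficient is $e^{O(\delta\log(1/\delta))d}$. We discarded at most a $4\delta$ fraction of the list, so $\|o-p\|_\infty\le4\delta$. For small $\delta$, both conclusions follow.
\end{proof}

\section{Constructing a Cover}\label{sec:cover}

For $X\subset P$, let $\cov(X)$ be the least number of vertex simplices of $P$ whose union contains $X$. By Carath\'eodory's theorem, and because affinely independent vertices extend to a vertex simplex,
\begin{equation}\label{eq:cara}
\cov(X)\le\binom{d+1+b}b\quad\text{if $X$ is in the hull of at most $d+1+b$ vertices of $P$.}
\end{equation}
So a small proportion of additional vertices costs very little.

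\subsection*{Translating a Simplex}
Our first use of additional vertices is to move a slightly shrunken simplex around freely.

\begin{lemma}\label{lem:translate}
Let $\sigma$ be a vertex simplex with centroid $o$. Suppose that its barycentric coordinate functions have absolute value at most $\Theta$ on $P$. If $s\in P$ and $0<\eta<1/2$, then
$$(1-2\eta)\sigma+\eta o+\eta s$$
lies in the convex hull of $\sigma$ and at most $b=\lceil(c+1)\log((d+1)\Theta)\rceil$ further vertices of $P$.
\end{lemma}

\begin{proof}
Every point of $P$ can be written as $\frac1{c+1}u+\frac c{c+1}z$ with $z\in P$, where the vertex $u$ selects a largest coordinate in each factor. Doing this $b$ times gives a convex combination
$$s=\sum_{i=1}^b\alpha_iu_i+\tau z,\qquad z\in P,\qquad\tau=\Bigl(\frac c{c+1}\Bigr)^b\le\frac1{(d+1)\Theta}.$$
The point $o'=(o+\tau z)/(1+\tau)$ has nonnegative barycentric coordinates, so it lies in $\sigma$. For $y\in\sigma$,
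$$(1-2\eta)y+\eta o+\eta s=(1-2\eta)y+\eta(1+\tau)o'+\eta\sum_i\alpha_iu_i$$
is a convex combination of the required kind.
\end{proof}

\subsection*{Points Away from the Boundary}
We use a theorem of Rogers and Zong \cite{RZ}. For convex bodies $B,Q\subset\R^d$ with $d\ge2$, the body $B$ can be covered by at most
$$(d\log d+d\log\log d+5d)\,\frac{\vol(B-Q)}{\vol(Q)}$$
translates of $Q$. Let $P^\eta$ be the set of points of $P$ whose standard coordinates are all at least $2\eta$.

\begin{proposition}\label{prop:inner}
Let $0<\eta\le1/4$. If $d$ is large in terms of $\eta$ and $c$, then $\cov(P^\eta)\le e^{O(\eta\log(1/\eta))d}L(P)$.
\end{proposition}

\begin{proof}
Put $\beta=\eta^2/(2c)$ and $\eps=\eta\beta$. For each $a\le c$, divide $\R^a$ into cubes of side $\beta$, and keep those on which all standard coordinates of $\Delta^a$ are at least $\eta$. Choose a dyadic point in each of these, and let $\mathcal F$ be the set of chosen points. A standard coordinate varies by at most $c\beta\le\eta$ on a cube. So the products $B$ of kept cubes cover $P^\eta$. They lie in $P$ and have disjoint interiors. It therefore suffices to show that
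\begin{equation}\label{eq:box}
\cov(B)\le e^{O(\eta\log(1/\eta))d}\Bigl(\frac{\sqrt d}e\Bigr)^d\int_Bw .
\end{equation}
Let $p\in B$ be the product of the chosen points. For $x\in B$ we have $w(p)\le(1+c\beta/\eta)^dw(x)\le e^{\eta d}w(x)$. Take $\sigma$ and $o$ from Proposition \ref{prop:large}.

Each standard coordinate of a uniform point of $\sigma$ is a sum of $h$ barycentric coordinates, for some $1\le h\le d$. So it is distributed as the $h$-th smallest of $d$ independent uniform points of $[0,1]$. By Hoeffding's inequality, it differs from its mean by more than $\eps$ with probability at most $2e^{-2\eps^2d}$. Hence, for large $d$, the convex body
$$\sigma'=\{y\in\sigma:\|y-p\|_\infty\le2\eps\}$$
has at least half the volume of $\sigma$.

Let $Q=(1-2\eta)\sigma'$. Then $\vol(B-Q)\le(\beta+4\eps)^d\le e^{4\eta d}\vol(B)$. By the theorem of Rogers and Zong, $B$ can be covered by at most
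$$e^{O(\eta d)}\,\frac{d!\vol(B)}{\cl(\sigma)}\le e^{O(\eta d)}\,\frac{d!}{d^{d/2}}\,w(p)\vol(B)\le e^{O(\eta d)}\Bigl(\frac{\sqrt d}e\Bigr)^d\int_Bw$$
translates of $Q$, each of which meets $B$.

Write such a translate as $Q+\eta o+\eta s$ with $s\in\R^d$. It contains a point $x=(1-2\eta)y+\eta o+\eta s$ with $x\in B$ and $y\in\sigma'$. Therefore
$$\eta\|s-p\|_\infty\le\|x-p\|_\infty+\|y-p\|_\infty+\|o-p\|_\infty\le c\beta+3\eps\le\eta^2 .$$
All standard coordinates of $p$ are at least $\eta$, so $s\in P$.

Finally we bound the barycentric coordinates $\lambda_k$ of $\sigma$. Replacing the $k$-th vertex of $\sigma$ by $z\in P$ multiplies the class by $|\lambda_k(z)|$. The new centroid is within $\eps+1/(d+1)\le2\eps$ of $p$ in every coordinate. Lemma \ref{lem:had}, with equal weights, gives
$$|\lambda_k(z)|\cl(\sigma)\le\frac{(d+1)^{(d+1)/2}}{w(p)}\Bigl(1+\frac{2\eps}\eta\Bigr)^d .$$
Thus $|\lambda_k(z)|\le e^{\eps d+2\eps d/\eta}\le e^{\eta d}$, and Lemma \ref{lem:translate} applies with $b=O(\eta d)$. By (\ref{eq:cara}), each translate is covered by $e^{O(\eta\log(1/\eta))d}$ vertex simplices. This proves (\ref{eq:box}).
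\end{proof}

\subsection*{Points Near the Boundary}
Given $\eta$, call a factor \emph{thin} at $x$ if one of the standard coordinates of $x$ in that factor is less than $2\eta$.

\begin{proposition}\label{prop:thin}
For each $0<\delta<1/2$ there is an $\eta_0>0$ with the following property. If $\eta\le\eta_0$ and $d$ is large, then the set $X$ of points with more than $\delta d$ thin factors satisfies $\cov(X)\le L(P)$.
\end{proposition}

\begin{proof}
Let $J\ge2$ be an integer to be chosen, and put $\eta_0=1/(2J(c+1))$ and $k=\lceil\delta d\rceil$. Given $x\in X$, let the vertex $u$ select a largest coordinate of $x$ in each factor. Choose $k$ thin factors, and mark a coordinate less than $2\eta$ in each. No marked coordinate is selected by $u$. There are at most $(c+2)^{2d}$ possibilities for $u$ and the marks.

By a fixed rule, split the $k$ factors into $J$ groups of sizes $1\le k_l\le2d/J$. Let $Q_l$ be the face of $P$ that agrees with $u$ outside the $l$-th group and that, in each factor of this group, is the edge from $u$ to the marked vertex. It is a cube of dimension $k_l$. Let $z_l\in Q_l$ be the point whose marked coordinates in the $l$-th group are those of $x$ divided by $2\eta$. Define $y$ by
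$$x=(1-2\eta J)\,y+2\eta\,(z_1+\cdots+z_J).$$
The marked coordinates of $y$ vanish. Its other coordinates are nonnegative, since those of $x$ selected by $u$ are at least $1/(c+1)\ge2\eta J$. So $y$ lies in the face $F$ where the marked coordinates vanish, which is a simplotope of dimension $d-k$.

Triangulate $F,Q_1,\dots,Q_J$ by Theorem \ref{thm:all}. Then $x$ lies in the hull of $J+1$ simplices, one from each triangulation, and these have at most $d+1+J$ vertices in all. The number of ways to choose them is at most
$$\pi^d\sqrt{(d-k)!\,k_1!\cdots k_J!}\le\pi^dd^{d/2}(2/J)^{k/2}.$$
By (\ref{eq:cara}),
$$\cov(X)\le(d+2)^J\bigl(\pi(c+2)^2(2/J)^{\delta/2}\bigr)^dd^{d/2}.$$
On the other hand, $L(P)\ge\theta^dd^{d/2}$ for some $\theta>0$ depending only on $c$. Choose $J$ so that $\pi(c+2)^2(2/J)^{\delta/2}<\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
By Proposition \ref{prop:lower} and the inequality $C^*\le C$, we need only bound $C(P)$ from above. Fix a small $\delta>0$, and let $\eta=\min(\delta,\eta_0)$. Proposition \ref{prop:thin} covers the points with more than $\delta d$ thin factors by at most $L(P)$ simplices.

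For the other points, there are $e^{O(\delta\log(1/\delta))d}$ possibilities for the set of thin factors. Fix one. Write $P=P'\times P''$, where $P'$ is the product of the thin factors, and let $d'\le c\delta d$ be the dimension of $P'$. The points in question lie in $P'\times(P'')^\eta$. Triangulate $P'$ by Theorem \ref{thm:all}, and cover $(P'')^\eta$ by Proposition \ref{prop:inner}. As in \cite{Ha}, give each resulting product of two simplices its standard triangulation, of size $\binom d{d'}$. Since $\Omega(P)=\Omega(P')\Omega(P'')$, the number of simplices used is at most
$$\binom d{d'}\,d^{d'/2}\,\Omega(P')\;e^{O(\eta\log(1/\eta))d}L(P'')\le e^{O(\delta\log(1/\delta))d}L(P).$$
Adding up, $C(P)\le e^{O(\delta\log(1/\delta))d}L(P)$ for all large $d$. Since $\delta$ was arbitrary, the theorem follows.
\end{proof}

\section{Discussion}\label{sec:discussion}

The main question left open is the exponential rate for triangulations. For factors of bounded dimension we have shown that
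$$e^{-o(d)}L(P)\le T(P)\le T^v(P)\le e^{d/2+o(d)}L(P),$$
and we have not been able to close the remaining gap of $\sqrt e$ per dimension. By Theorem \ref{thm:cover}, no lower bound that holds for covers can narrow it. This includes the linear programs of \cite{BS,SS} and every weighted volume argument that allows simplices to overlap. A better lower bound must use the fact that the simplices have disjoint interiors. It would also show that $C<T$ for large cubes, and to our knowledge no cube is known for which these numbers differ.

The hypothesis on the factors in Theorem \ref{thm:cover} cannot simply be dropped. For a single simplex $C(P)=1$, while $L(P)=(2\pi/e)^{d/2+o(d)}$. It would be interesting to know whether $\max c_i=o(d)$ is enough.

Finally, our results concern high dimensions, and we make no claim to improve the entries tabulated in \cite{SS}. The triangulation of Section \ref{sec:triangulations} is nevertheless easy to use in any dimension. Once the heights are drawn, the simplex containing a given point is found by solving one linear program.

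\end{document}
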